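\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Prob}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{On extreme points and diameter 2 properties in $C(K)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact metrizable space. We show that the Krein--Milman and Radon--Nikod\'ym properties are equivalent for closed bounded convex subsets of $C(K)$ if and only if the Cantor--Bendixson derivative $K^{(\omega^\omega)}$ is empty. Sufficiency is a theorem of Pavlakos and Petrakis. For necessity, we construct a closed convex subset of the unit sphere of $C[0,\omega^{\omega^\omega}]$ in which every convex combination of slices has diameter $2$, although each of its closed convex subsets is the closed convex hull of its extreme points.
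\end{abstract}

\maketitle

\section{Introduction}

Scalars are real throughout. Let $C$ be a nonempty closed bounded convex subset of a Banach space $X$. A \emph{slice} of $C$ is a nonempty intersection of $C$ with an open half-space. The set $C$ is said to have the
\begin{itemize}
\item \emph{Radon--Nikod\'ym property} (RNP) if each nonempty closed convex subset of $C$ has slices of arbitrarily small diameter;
\item \emph{Krein--Milman property} (KMP) if each closed convex subset of $C$ is the closed convex hull of its extreme points;
\item \emph{strong diameter $2$ property} if $C$ lies in the unit ball and all convex combinations of slices of $C$ have diameter $2$.
\end{itemize}
For the unit ball, the last condition is the strongest of the three diameter $2$ properties whose duality with octahedrality was worked out by Haller, Langemets, and P\~oldvere \cite{HLP}. It is an extreme way of failing the RNP, and one may ask whether it forces a failure of the KMP as well.

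Lindenstrauss proved that the RNP implies the KMP (see \cite{Ph}). The converse is an old problem, both for spaces and for convex sets (see \cite{AD}, and \cite{Al} for a recent mention). It holds for dual spaces \cite{HM}, for Banach lattices \cite{BT}, and for spaces isomorphic to their squares \cite{S1}. For sets, the main positive result is Schachermayer's \cite{S2}: the two properties are equivalent for strongly regular sets, that is, for sets whose convex subsets have convex combinations of slices of arbitrarily small diameter. He deduced that they are equivalent for subsets of $c_0$. Related recent work can be found in \cite{LM} and \cite{Ch}.

The result closest to ours goes well beyond $c_0$.

\begin{proposition}[Pavlakos and Petrakis \cite{PP}]\label{PP}
For every $k\in\mathbb N$, a closed bounded convex subset of $C[0,\omega^{\omega^k}]$ with the KMP has the RNP.
\end{proposition}

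We prove that this breaks down, as badly as possible, in the very next space of the isomorphic scale of $C(K)$ spaces.

\begin{theorem}\label{main}
The unit sphere of $C[0,\omega^{\omega^\omega}]$ contains a closed convex set which has both the strong diameter $2$ property and the KMP.
\end{theorem}

The set in Theorem~\ref{main} fails the RNP, although it lies in a $c_0$-saturated space with dual $\ell_1$. Together with Proposition~\ref{PP}, it settles the problem for subsets of all separable $C(K)$ spaces.

\begin{theorem}\label{class}
For a compact metrizable space $K$, these conditions are equivalent:
\begin{itemize}
\item[{\rm(i)}] every closed bounded convex subset of $C(K)$ with the KMP has the RNP;
\item[{\rm(ii)}] no closed convex subset of the unit ball of $C(K)$ has both the KMP and the strong diameter $2$ property;
\item[{\rm(iii)}] $K^{(\omega^\omega)}=\emptyset$.
\end{itemize}
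\end{theorem}

\begin{remark}
These are results about convex sets. We do not settle whether a whole Banach space with the KMP must have the RNP. The span of our set contains $c_0$ and therefore fails the KMP.
\end{remark}

The paper is arranged as follows.

In Section~\ref{sec2}, we put a norm on the measures on the Cantor set, embed the resulting space into $C[0,\omega^{\omega^\omega}]$, and obtain a set $C$ of probability measures with the strong diameter $2$ property. The norm uses the weights of Schlumprecht \cite{Sch} and the coding of Maurey and Rosenthal \cite{MR}, as developed by Gowers and Maurey \cite{GM}. We add two restrictions to their scheme: a pointwise bound, which keeps $C$ bounded, and a locality condition, which allows functionals to be cut down to prescribed regions.

In Section~\ref{sec3}, we show that, at a generic point of a closed convex subset of $C$, multiplication by certain functions is continuous. In Section~\ref{sec4}, we show that a divergent martingale starting at that point would make one of these multiplications discontinuous. Extreme points are then supplied by Edgar's martingale argument \cite{E}, and the theorems follow in Section~\ref{sec5}.

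\section{A set with the strong diameter 2 property}\label{sec2}

Let $\Omega=\{0,1\}^{\mathbb N}$. For $n\geq0$, let $\pi_n\colon\Omega\to\Omega$ replace all coordinates after the $n$th by $0$, and put $T=\bigcup_n\pi_n(\Omega)$. An \emph{$n$-cell} is a set obtained by prescribing the first $n$ coordinates. We write $M$ for the finite signed measures on $\Omega$, $\|\cdot\|_1$ for total variation, $\Prob$ for the weak$^*$ compact set of probability measures, and $\mu(f)=\int f\,d\mu$. Put $P_n\mu=\mu\circ\pi_n^{-1}$, and $P_I=P_b-P_a$ for an interval $I=(a,b]$ of integers. Then $\|P_n\mu\|_1\leq\|\mu\|_1$ and $P_IP_J=P_{I\cap J}$.

\begin{definition}
A \emph{frame} on $I=(a,b]$ is a finite sequence $\Phi=(\varphi_\tau)$ of rational-valued functions with $\varphi_\tau\circ\pi_b=\varphi_\tau$ and $\varphi_\tau\circ\pi_a=0$. It \emph{starts after} $n$ if $a\geq n$. Its \emph{signed sums} are the functions $\sum_\tau\theta_\tau\varphi_\tau$ with $\theta_\tau\in\{0,1,-1\}$. We put
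\[
|\Phi|=\sum_\tau|\varphi_\tau|,\qquad \Phi[\mu]=\sum_\tau|\mu(\varphi_\tau)|=\Phi[P_I\mu].
\]
Frames are \emph{successive} if each of their intervals lies to the left of the next.
\end{definition}

Let $m_1=4$ and $m_{j+1}=m_j^{j+5}$. The \emph{$j$-amalgam} of successive frames is the frame, on the interval they span, consisting of all their functions divided by $m_j$. There are countably many frames. Fix an injection $\sigma$ from the tuples $(j,\Phi_1,\dots,\Phi_i)$, $i\geq0$, to the even integers, with $\sigma(j,\Phi_1,\dots,\Phi_i)>j$.

\begin{definition}
Let $W_0$ consist of $0$, $\pm1$, and the functions $\pm\one_c$, where $c$ is a cell whose last prescribed coordinate is $1$. Put $s_{0,j}=0$. Suppose that $W_k$ and the seminorms $s_{k,j}$ have been defined.
\begin{itemize}
\item A frame on $(a,b]$ is a \emph{$k$-frame} if all its signed sums belong to $W_k$ and each of its functions vanishes outside some $2^k$ or fewer $a$-cells.
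\item Successive $k$-frames $\Phi_1,\dots,\Phi_d$ are \emph{$j$-admissible} if $d\leq m_j^2$ and $\sum_i|\Phi_i|\leq m_j$ on $\Omega$. For odd $j$, we also require that, for every $i$,
\[
\Phi_i[\mu]\leq s_{k,\sigma(j,\Phi_1,\dots,\Phi_{i-1})}(\mu)\quad\text{for all $\mu\in M$.}
\]
\item $s_{k+1,j}(\mu)$ is the supremum of $m_j^{-1}\sum_i\Phi_i[\mu]$ over such sequences.
\item $W_{k+1}$ consists of $W_k$, the signed sums of $j$-amalgams of $j$-admissible sequences of $k$-frames ($j\geq1$), and the averages $(f_1+\dots+f_N)/N$ with $f_i\in W_k$ and $f_i\circ\pi_N=0$.
\end{itemize}
Finally, put
\[
p_k(\mu)=\sup_{f\in W_k}|\mu(f)|,\qquad \|\mu\|=\sup_{k\geq1}\frac{p_k(\mu)}k .
\]
\end{definition}

By induction, the functions in $W_k$ are bounded by $1$, and $p_k$, $s_{k,j}$, and the class of $k$-frames increase with $k$. A $k$-frame satisfies $|\Phi|\leq1$ and $\Phi[\cdot]\leq p_k$. The $j$-amalgam of any subsequence of a $j$-admissible sequence of $k$-frames is a $(k+1)$-frame $\Phi$ with $\Phi[\cdot]\leq s_{k+1,j}$. Moreover,
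\begin{gather}
p_{k+1}=\max\Bigl\{p_k,\ \sup_j s_{k+1,j}\Bigr\}\leq\|\cdot\|_1,\label{e1}\\
s_{k+1,j}(\mu)\leq\frac1{m_j}\sup\sum_{i\leq m_j^2}p_k(P_{I_i}\mu),\label{e2}
\end{gather}
where the last supremum is over successive intervals.

Since $W_0$ spans the locally constant functions, $\|\cdot\|$ is a norm on $M$, and bounded sequences of measures that converge in this norm converge weak$^*$. The norm is weak$^*$ lower semicontinuous, and $\|\cdot\|\leq\|\cdot\|_1$. Put
\[
M_0=\{\mu\in M\colon\|\mu-P_n\mu\|\to0\},\qquad C=\Prob\cap M_0,
\]
and let $X$ be the completion of $(M_0,\|\cdot\|)$. Since $s_{k,j}(P_n\mu)\leq n\|\mu\|_1/m_j$,
\begin{equation}\label{e3}
\lim_{j\to\infty}s_{k,j}(\mu)=0\quad\text{for $\mu\in M_0$.}
\end{equation}

\begin{proposition}\label{embed}
The space $X$ embeds isometrically into $C[0,\omega^{\omega^\omega}]$.
\end{proposition}

\begin{proof}
Regard $W_k$ as a subset of $[-1,1]^T$, and let $K_k$ be its closure. We claim that $K_k$ is countable and $K_k^{(\omega^k)}\subset\{0\}$. This is clear for $k=0$.

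Recall that the height of a countable compact space (the order of its last nonempty derivative) does not increase under continuous maps. The height of a product is the Hessenberg sum of the heights. Given the claim for $k$, a continuous image of a finite power of $K_k$ is therefore countable and of height less than $\omega^{k+1}$.

The $N$-term averages in $W_{k+1}$ lie in such an image and vanish on $\pi_N(\Omega)$. The signed sums of $j$-amalgams lie in such an image and are bounded by $n/m_j$ on $\pi_n(\Omega)$. Thus $K_{k+1}$ is the union of $\{0\}$ and a sequence of countable compact sets of height less than $\omega^{k+1}$ which converges to $0$. The claim follows.

For the same reason, $K=\bigcup_{k\geq1}k^{-1}K_k$ is countable and compact, with $K^{(\omega^\omega)}\subset\{0\}$. By the Mazurkiewicz--Sierpi\'nski theorem (see \cite{Se}), $K$ is homeomorphic to $[0,\alpha]$ for some $\alpha\leq\omega^{\omega^\omega}$. The finitely supported measures on $T$ are dense in $X$, and each of them defines a continuous function on $K$ whose supremum norm is its norm in $X$.
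\end{proof}

Let $q_k^n(\mu)$ be the supremum of $\Phi[\mu]$ over the $k$-frames starting after $n$, and put $q_k=\lim_nq_k^n$.

\begin{lemma}\label{tail}
One has $q_k^n(\mu)\leq p_k(\mu-P_n\mu)\leq(k+1)q_k^n(\mu)$. Consequently, $\mu\in M_0$ if and only if $q_k(\mu)=0$ for all $k$.
\end{lemma}

\begin{proof}
The first inequality is clear, and so is the second for $k=0$. Consider an admissible sequence of $k$-frames. Those on intervals inside $(0,n]$ annihilate $\mu-P_n\mu$. At most one interval $(a,b]$ has $a<n<b$. The amalgam of the remaining frames starts after $n$. By \eqref{e1},
\[
p_{k+1}(\mu-P_n\mu)\leq p_k(\mu-P_n\mu)+q_{k+1}^n(\mu),
\]
and induction applies.
\end{proof}

The next lemma is our only upper estimate for long sums. For an interval $E$ of indices, we write $z_E=\sum_{i\in E}z_i$.

\begin{lemma}\label{upper}
Let $j\geq2$ and $\ell\geq1$. Let $z_1,\dots,z_d\in M$ satisfy $\|z_i\|_1\leq4$ and $z_i=P_{J_i}z_i$ for some successive intervals $J_i$. If $s_{\ell,j'}(z_E)\leq4$ for all $E$ and all $j'\geq j$, then
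\[
p_\ell(z_1+\dots+z_d)\leq4(5m_{j-1})^\ell .
\]
\end{lemma}

\begin{proof}
Put $A_k=\max_Ep_k(z_E)$. A function in $W_0$ acts on at most one $z_i$, so $A_0\leq4$. For any interval $I$, the measure $P_Iz_E$ is some $z_{E'}$ plus at most two terms of total variation at most $8$. For $k<\ell$ and $j'<j$, \eqref{e2} gives $s_{k+1,j'}(z_E)\leq m_{j-1}(A_k+16)$. By \eqref{e1} and the hypothesis, $A_{k+1}\leq m_{j-1}(A_k+16)$. Hence $A_k\leq4(5m_{j-1})^k$ for $k\leq\ell$.
\end{proof}

We shall use it together with
\begin{equation}\label{e4}
\lim_{j\to\infty}\frac{(5m_{j-1})^\ell}{m_j}=0,\qquad \|\mu\|\leq\max\Bigl\{p_\ell(\mu),\frac{\|\mu\|_1}{\ell}\Bigr\}.
\end{equation}

\begin{proposition}\label{sd2p}
The set $C$ is a closed convex subset of the unit sphere of $X$ with the strong diameter $2$ property.
\end{proposition}

\begin{proof}
Clearly $C$ is convex and lies in the unit sphere. A Cauchy sequence in $C$ converges weak$^*$ to some $\mu\in\Prob$. By lower semicontinuity it converges in norm, and $\mu\in C$ by Lemma~\ref{tail}. Thus $C$ is closed. It is the closed convex hull of $\{\delta_t\colon t\in T\}$.

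Let $t\in T$. For $n$ beyond the support of $t$, let $t^n$ be $t$ with its $n$th coordinate changed to $1$. Then $z=\delta_{t^n}-\delta_t$ satisfies $z=P_{(n-1,n]}z$, and so $s_{\ell,j'}(z)\leq2/m_{j'}$. Lemma~\ref{upper} therefore applies to any $m_j$ of these measures. By \eqref{e4}, their averages tend to $0$ as $j\to\infty$, uniformly in the choice. Hence $\delta_{t^n}\to\delta_t$ weakly.

Let $S_1,\dots,S_N$ be slices of $C$, and choose $t_r\in T$ with $\delta_{t_r}\in S_r$. Take an even $j$ with $m=m_j\geq2N$. By the weak convergence just proved, there are $2N$ successive $m$-element sets $F_r^\pm\subset\mathbb N$, beyond the supports of all the $t_r$, such that the points $t_r^\pm=t_r+\one_{F_r^\pm}$ satisfy $\delta_{t_r^\pm}\in S_r$.

For $n\in F_r^\pm$, let $c_n$ be the $n$-cell containing $t_r^\pm$. Cells that come from different sets $F_r^\pm$ are disjoint, so the $0$-frames $(\one_{c_n})$ form a $j$-admissible sequence. For all convex coefficients $\lambda_r$, it gives
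\[
\Bigl\|\sum_r\lambda_r\delta_{t_r^+}-\sum_r\lambda_r\delta_{t_r^-}\Bigr\|\geq\frac1m\sum_r2m\lambda_r=2.\qedhere
\]
\end{proof}

\section{Generic points}\label{sec3}

From now on, $D$ is a nonempty closed convex subset of $C$, and $\widehat D=\{ty\colon t\geq0,\ y\in D\}$. For a Borel probability $Q$ on $\Prob$, we denote its barycentre by $\mu_Q=\int\xi\,dQ(\xi)$.

\begin{definition}
A Borel probability $\nu$ on $\Prob$ is a \emph{decomposition} of $x\in D$ if $\mu_\nu=x$ and $\mu_Q\in D$ for every probability $Q\ll\nu$.
\end{definition}

The set $C$ is Borel in $\Prob$ by Lemma~\ref{tail}. Its norm and weak$^*$ Borel structures agree, because it is separable and closed balls are weak$^*$ closed. The following lemma is essentially the argument of \cite{E}.

\begin{lemma}\label{edgar}
If every decomposition of $x\in D$ is carried by $C$, then $x$ lies in the closed convex hull of $\ext D$.
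\end{lemma}

\begin{proof}
First, a decomposition $\nu$ of $x$ is carried by $D$. Indeed, for almost every $\xi$, each closed ball centred at $\xi$ has positive measure. The barycentre of $\nu$ conditioned on such a ball belongs both to the ball and to $D$.

Let $\phi$ be a strictly convex weak$^*$ continuous function on $\Prob$. For probabilities on $D$, write $\lambda\preceq\lambda'$ if they are the laws of the two terms of a martingale. Starting from $\lambda_0=\delta_x$, choose $\lambda_{n+1}\succeq\lambda_n$ with
\[
\int\phi\,d\lambda_{n+1}\geq\sup_{\lambda'\succeq\lambda_n}\int\phi\,d\lambda'-2^{-n}.
\]
Realize the $\lambda_n$ as the laws of a Markov martingale $(\xi_n)$. It converges weak$^*$ almost surely to some $\xi$, whose law we call $\nu$.

The mean of $\xi$ with respect to a probability density depending on $\xi_0,\dots,\xi_n$ equals that of $\xi_n$, and so lies in $D$. Such densities approximate all densities in $L_1$, and $\|\cdot\|\leq\|\cdot\|_1$. Hence $\nu$ is a decomposition of $x$, and is carried by $D$. Since $\nu\succeq\lambda_n$ for all $n$, no $\lambda'\succeq\nu$ has $\int\phi\,d\lambda'>\int\phi\,d\nu$.

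By the Jankov--von Neumann selection theorem \cite[18.1]{Ke}, there is a $\nu$-measurable map $h$ with $\xi\pm h(\xi)\in D$, and $h(\xi)\neq0$ for $\xi\in D\setminus\ext D$. Strict convexity forces $h=0$ almost everywhere. Thus $x$ is the barycentre of a measure carried by $\ext D$.
\end{proof}

For $x\in D$ and a continuous function $g$ on $\Omega$, put
\[
\osc_x(g)=\limsup_{x'\in D,\ \|x'-x\|\to0}\|g\,(x'-x)\|.
\]
This is a seminorm, and $\osc_x(g)\leq2x(|g|)$. It therefore extends to a continuous seminorm on $L_1(x)$. Call a Borel function $0\leq g\leq1$ a \emph{splitting} of $x$ if $gx$ and $(1-g)x$ belong to $\widehat D$. Let $\Sigma_x$ be the $\sigma$-algebra generated by the splittings of $x$.

\begin{proposition}\label{generic}
For all $x$ in a residual subset of $D$, one has $\osc_x(\one_B)=0$ for every $B\in\Sigma_x$.
\end{proposition}

\begin{proof}
Let $g_0$ range over the rational-valued locally constant functions, $\gamma$ over the positive rationals, and $U$ over a countable base of $M_0$. Put
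\[
A(g_0,\gamma,U)=\{x'\in D\colon\|y'-g_0x'\|_1<\gamma\text{ for some }y'\in U\cap\widehat D\}.
\]
The boundary of a closed set is nowhere dense. Hence all $x$ in a residual set have this property: whenever $x$ belongs to one of these sets $A$, it lies in the interior of $\overline A$. Fix such an $x$.

We show that $\osc_x(fg)=0$ if $|f|\leq1$, $\osc_x(f)=0$, and $g$ is a splitting. The kernel of $\osc_x$ is closed in $L_1(x)$ and contains $1$. It will then contain all polynomials in splittings, and hence all bounded $\Sigma_x$-measurable functions.

Let $\gamma>0$ be rational. Choose rational-valued locally constant $f_0,g_0$, bounded by $1$ and within $\gamma$ of $f,g$ in $L_1(x)$. As $\osc_x(f_0)<2\gamma$, there is an $r>0$ such that $\|f_0(x''-x)\|<2\gamma$ whenever $x''\in D$ and $\|x''-x\|<r$.

Put $y=gx$, and take $U\ni y$ of diameter less than $\min\{r/2,\gamma,1\}$. Let $y'\in U\cap\widehat D$. Then $w=y'+x-y\in\widehat D$, and $x''=w/w(\Omega)\in D$ satisfies $\|w-x''\|_1\leq\|y'-y\|$. Thus $\|x''-x\|<r$, and
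\[
\|f_0(y'-y)\|\leq\|f_0(x''-x)\|+\|w-x''\|_1<3\gamma.
\]
Now $x\in A=A(g_0,\gamma,U)$. For $x'\in A$, with witness $y'$,
\[
\|f_0g_0(x'-x)\|\leq\|g_0x'-y'\|_1+\|f_0(y'-y)\|+\|y-g_0x\|_1\leq5\gamma.
\]
By lower semicontinuity, this bound persists on $\overline A$, which is a neighbourhood of $x$. Hence $\osc_x(f_0g_0)\leq5\gamma$ and $\osc_x(fg)\leq9\gamma$.
\end{proof}

\section{Discontinuity of multiplication}\label{sec4}

This section proves the counterpart of Proposition~\ref{generic}.

\begin{proposition}\label{key}
If $x\in D$ has a decomposition which is not carried by $C$, then $\osc_x(\one_B)>0$ for some $B\in\Sigma_x$.
\end{proposition}

Fix such a decomposition $\nu$. By Lemma~\ref{tail}, there are $k\geq1$ and $\delta\in(0,1)$ for which
\[
\Gamma=\{\xi\in\Prob\colon q_k(\xi)>6\delta\}
\]
has positive $\nu$-measure. We shall alter $\nu$ on $\Gamma$ so that its barycentre moves very little, while the product of the barycentre with a fixed function moves by a definite amount.

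We first need frames that avoid a prescribed clopen set $Z$. Define $q_k(\mu;Z)$ in the same way as $q_k(\mu)$, using only frames that vanish on $Z$.

\begin{lemma}\label{shadow}
There is a $\nu$-measurable family of positive measures $\eta_\xi$, of mass at most $2^k$, such that
\[
q_k(\xi;Z)\geq q_k(\xi)-\eta_\xi(Z)\quad\text{for all clopen $Z$.}
\]
\end{lemma}

\begin{proof}
Fix $\xi$. Choose $k$-frames $\Phi^n$ on intervals $(a_n,b_n]$, with $a_n\to\infty$ and $\Phi^n[\xi]\to q_k(\xi)$. For each function $\varphi$ of $\Phi^n$, put the mass $|\xi(\varphi)|$ at one point of each $a_n$-cell that meets its support. This gives a measure $\eta^n$ of mass at most $2^k$.

For large $n$, the set $Z$ is a union of $a_n$-cells. Deleting from $\Phi^n$ the functions that do not vanish on $Z$ then lowers $\Phi^n[\xi]$ by at most $\eta^n(Z)$. Hence any weak$^*$ cluster point of $(\eta^n)$ has the required property. That property is a countable family of Borel conditions on $(\xi,\eta)$, so the Jankov--von Neumann theorem gives a measurable choice.
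\end{proof}

We shall twice use the following \emph{grouping} of a frame $\Phi$ starting after $a$, relative to a measure $\mu$. Multiply each function $\varphi$ of $\Phi$ by $\sign\mu(\varphi)$, and add together those functions whose supports meet exactly the same $a$-cells. The new frame has at most $2^{2^a}$ functions. Its signed sums are signed sums of $\Phi$, and the integral of the sum of its functions against $\mu$ is $\Phi[\mu]$.

\begin{lemma}\label{basic}
Let $Z$ be clopen, and suppose that $q_k(\xi;Z)>3\delta$ on a set $S$ with $\nu(S)>0$. Let $\rho$ be a finite positive measure, $a\in\mathbb N$, and $\eps>0$. Then there is a $(k+1)$-frame $\Phi=(\varphi_\tau)$, starting after $a$ and vanishing on $Z$, such that $\rho(|\Phi|)<\eps$ and $\sum_\tau\xi(\varphi_\tau)>\delta$ for all $\xi$ in a subset of $S$ of positive measure.
\end{lemma}

\begin{proof}
Increase $a$ so that $Z$ is a union of $a$-cells. Let $\mathcal T$ be the family of all sets of at most $2^k$ $a$-cells disjoint from $Z$. For $n\geq a$, let $\mathcal K_n$ consist of the families $(\varphi_\tau)_{\tau\in\mathcal T}$ with all signed sums in $W_k$, such that $\varphi_\tau\circ\pi_n=0$ and $\varphi_\tau$ vanishes outside $\bigcup\tau$. Define seminorms on $M^{\mathcal T}$ by
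\[
\mathfrak q_n(\mathbf b)=\sup_{\mathcal K_n}\sum_\tau b_\tau(\varphi_\tau),\qquad \mathfrak q=\lim_n\mathfrak q_n=\inf_n\mathfrak q_n.
\]
Write $\bar\mu=(\mu,\dots,\mu)$. Then $\mathfrak q(\mathbf b)\leq\sum_\tau\|b_\tau\|_1$, and $\mathfrak q(\bar\mu)=0$ for $\mu\in M_0$. By grouping, $\mathfrak q(\bar\xi)>3\delta$ on $S$.

For fixed $\mathbf b$, the set of $\xi\in S$ with $\mathfrak q(\bar\xi-\mathbf b)\leq3\delta/2$ is null. Otherwise, average over it, using Jensen's inequality for $\mathfrak q_n$ and monotone convergence. The barycentre lies in $D\subset M_0$, so we obtain $\mathfrak q(\mathbf b)\leq3\delta/2$. This gives $\mathfrak q(\bar\xi)\leq3\delta$ on that set, a contradiction. Since $L_1(\rho)$ is separable, almost every $\xi\in S$ satisfies
\[
\mathfrak q(\bar\xi-\mathbf b)\geq3\delta/2\quad\text{whenever all $b_\tau\ll\rho$.}
\]

Fix such a $\xi$. Put $L=1/\eps$, and choose $N\geq a$ with $|\mathcal T|(1+L\rho(\Omega))N^{-1/2}<\delta/4$. Apply the minimax theorem to $\operatorname{conv}\mathcal K_N$ and the weakly compact convex set $\{\mathbf b\colon|b_\tau|\leq L\rho\text{ for all }\tau\}$. It gives $(\varphi_\tau)\in\operatorname{conv}\mathcal K_N$ with
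\begin{equation}\label{e5}
\sum_\tau\xi(\varphi_\tau)-L\sum_\tau\rho(|\varphi_\tau|)>5\delta/4 .
\end{equation}
We now use Maurey's empirical method \cite{Pi}. Replace this convex combination by the average of $N$ independent samples from it. For each $\tau$ and each point of $\Omega$, the expected error is at most $N^{-1/2}$. Hence, for some sample, the left side of \eqref{e5} still exceeds $\delta$.

The sampled family is a $(k+1)$-frame $\Phi$ on some $(a,b]$, and it vanishes on $Z$. It satisfies $\sum_\tau\xi(\varphi_\tau)>\delta$ and $\rho(|\Phi|)<1/L$. As there are only countably many frames, one of them works on a set of positive measure.
\end{proof}

The remaining constructions share one format. For $S\subset\Gamma$ of positive measure, let $\Q(S)$ be the set of probabilities $Q\ll\nu$ carried by $S$, and put $\eta_Q=\int\eta_\xi\,dQ$. For $Q=(Q^1,Q^2)\in\Q(S_1)\times\Q(S_2)$, put
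\[
\mu_Q=\tfrac12(\mu_{Q^1}+\mu_{Q^2}),\qquad \eta_Q=\eta_{Q^1}+\eta_{Q^2}.
\]
We call the convex sets of both kinds \emph{state spaces}. In both cases, $\mu_Q\in D$.

\begin{definition}
A \emph{request} in a state space $\Q$ is a tuple $(Q,Z,\rho,a,\eps)$, where $Q\in\Q$, $Z$ is clopen with $\eta_Q(Z)<\delta$, $\rho$ is a finite positive measure, $a\in\mathbb N$, and $\eps>0$. An \emph{answer} is a pair $(R,\Phi)$, where $R\in\Q$ and $\Phi$ is a frame starting after $a$, such that $|\Phi|\leq1$ and
\begin{gather}
\|P_a(\mu_R-\mu_Q)\|_1+\|P_a(\eta_R-\eta_Q)\|_1<\eps,\label{A1}\\
\Phi\text{ vanishes on }Z,\qquad \rho(|\Phi|)<\eps.\label{A2}
\end{gather}
The \emph{move} of the answer is $\mu_R-\mu_Q$.
\end{definition}

An answer remains an answer when $a$ is decreased. We may therefore always assume that $a$ is as large as we need, and in particular that $Z$ is a union of $a$-cells.

We shall produce frames $\Phi_{r,l}$ in at most $m$ rounds, indexed by $r$, with $m-1$ frames in each round. The frames of round $r$ will vanish on
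\begin{equation}\label{Zr}
Z_r=Z\cup\bigcup_{r'<r}\Bigl\{\sum_l|\Phi_{r',l}|>1/m\Bigr\}.
\end{equation}
At any point, at most one round then contributes more than $1/m$ to $\sum_{r,l}|\Phi_{r,l}|$. Consequently,
\begin{equation}\label{cap}
\sum_{r,l}|\Phi_{r,l}|\leq m,\qquad\text{and}\qquad \one_{Z_r\setminus Z}\leq m\sum_{r'<r}\sum_l|\Phi_{r',l}|.
\end{equation}

\begin{lemma}\label{first}
Every request in $\Q(S)$ has an answer $(R,\Phi)$ in which $\Phi$ is a $(k+2)$-frame and $\Phi[\mu_R]>\delta/4$.
\end{lemma}

\begin{proof}
The set $S'=\{\xi\in S\colon\eta_\xi(Z)<2\delta\}$ has $Q(S')>1/2$. Up to a $Q$-null set, partition it into sets $E_1,\dots,E_N$ of positive $Q$-measure, on each of which $P_a\xi$ and $P_a\eta_\xi$ vary by less than $\eps/3$ in total variation. Choose an even $j$ with $m=m_j\geq N$. Let $0<\gamma<\delta/m$ be small, and put $\eps'=\gamma m^{-2}\min_rQ(E_r)$.

In round $r$, we construct $m-1$ frames and a probability $Q_r\in\Q(E_r)$. Each frame will have integral less than $\eps'$ against
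\[
\rho_r=\rho+\mu_Q+\eta_Q+\sum_{r'<r}\mu_{Q_{r'}}.
\]
Let $e_r=\sum_{r'<r}\sum_l|\Phi_{r',l}|$. Then $(\mu_Q+\eta_Q)(e_r)<\gamma Q(E_r)$. Hence $(\xi+\eta_\xi)(e_r)<\gamma$ on a subset of $E_r$ of positive measure. On that subset, \eqref{cap} gives $\eta_\xi(Z_r)<3\delta$, and so $q_k(\xi;Z_r)>3\delta$.

Apply Lemma~\ref{basic} $m-1$ times, with $Z_r$, $\rho_r$, and $\eps'$. Each time, shrink the subset and start after $a$ and after all earlier frames. Let $Q_r$ be $\nu$ conditioned on the last subset. Then $\Phi_{r,l}[\mu_{Q_r}]>\delta$ for all $l$, and $\mu_{Q_r}(e_r)<\gamma$.

Put $R=Q|_{S\setminus S'}+\sum_rQ(E_r)Q_r$. The choice of the $E_r$ gives \eqref{A1}. By \eqref{cap}, the frames form a $j$-admissible sequence. Their $j$-amalgam $\Phi$ is a $(k+2)$-frame, and it satisfies \eqref{A2} if $\gamma$ is small. Each $|\Phi_{r,l}|$ has integral less than $\gamma$ against $\mu_Q$ and against every $\mu_{Q_{r'}}$ with $r'\neq r$. Therefore $\Phi_{r,l}[\mu_R]\geq Q(E_r)\delta-2\gamma$, and
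\[
\Phi[\mu_R]\geq\frac{m-1}m\Bigl(\frac\delta2-2N\gamma\Bigr)>\frac\delta4
\]
for small $\gamma$.
\end{proof}

The next lemma combines many answers into one. It will be applied three times.

\begin{lemma}\label{repeat}
Let $\Q$ be a state space, let $g\colon\Omega\to[0,1]$ be locally constant, and let $u>0$. Suppose that a rule answers requests in $\Q$ one after another, possibly depending on its earlier answers, and always with $\Phi[g\mu_R]>u$.

Let $\ell,j\geq1$, $m=m_j$, and $d=m(m-1)$. Given a request $(Q,Z,\rho,a,\eps)$, one can put $d$ requests to the rule, each with last entry at most $1/d$, so that the resulting frames $\Phi_1,\dots,\Phi_d$ and moves $z_1,\dots,z_d$ have these properties:
\begin{itemize}
\item[{\rm(a)}] the frames are successive, and $\sum_i|\Phi_i|\leq m$;
\item[{\rm(b)}] their $j$-amalgam $\Phi$ belongs to an answer $(R,\Phi)$ to the given request, with move $m^{-1}\sum_iz_i$ and with $\Phi[g\mu_R]>u/2$;
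\item[{\rm(c)}] $\sum_ip_\ell(z_i-P_{J_i}z_i)<1$ for some successive intervals $J_i$;
\item[{\rm(d)}] $s_{\ell,j'}(\mu_R-\mu_Q)\leq9/m_{j'}$ for all $j'<j$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that $g$ depends only on the first $a$ coordinates, and let $\eps'>0$ be small. There are $m$ rounds, and each begins at $Q_{r,0}=Q$. For $l=1,\dots,m-1$, the request
\[
\Bigl(Q_{r,l-1},\ Z_r,\ \rho+\mu_Q+\eta_Q+\sum_{r'<r}\mu_{Q_{r'}},\ a_i,\ \eps'\Bigr)
\]
produces the answer $(Q_{r,l},\Phi_{r,l})$. Here $Q_r=Q_{r,m-1}$, the set $Z_r$ is given by \eqref{Zr}, and $i$ is the running number of the step. We take $a_1=a$. After step $i$, we choose $a_{i+1}$ beyond the interval of $\Phi_i$ and so large that
\[
p_\ell(z_i-P_bz_i)<\eps'\quad\text{for all $b\geq a_{i+1}$.}
\]
This is possible because $z_i\in M_0$. By \eqref{cap} and \eqref{A1},
\[
\eta_{Q_{r,l}}(Z_r)\leq\eta_Q(Z)+m^3\eps'+m\eps'<\delta
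\]
for small $\eps'$, so all the requests are legitimate.

Property (a) follows from \eqref{cap}. Property (c) holds with $J_i=(a_i,a_{i+1}]$, because $p_\ell(z_i-P_{J_i}z_i)<2\eps'$.

Put $R=m^{-1}\sum_rQ_r$. For small $\eps'$, the pair $(R,\Phi)$ satisfies \eqref{A1} and \eqref{A2}. The moves that follow $\Phi_{r,l}$ are small on the coordinates on which $g$ and $\Phi_{r,l}$ depend. Hence
\[
\Phi_{r,l}[g\mu_{Q_r}]>u-m\eps',\qquad \mu_{Q_{r'}}(|\Phi_{r,l}|)<m\eps'\quad(r'\neq r).
\]
For $r'<r$, the second inequality comes from \eqref{A2}. For $r'>r$, it comes from \eqref{A2} for $\mu_Q$ together with \eqref{A1}. Thus $\Phi_{r,l}[g\mu_R]>u/m-m\eps'$. Summing and dividing by $m\geq4$ gives (b) for small $\eps'$.

For (d), let $w_r=\mu_{Q_r}-\mu_Q$, and let $J^r$ be the union of the intervals $J_i$ of round $r$. Then $\|w_r\|_1\leq2$ and $p_\ell(w_r-P_{J^r}w_r)<2m\eps'$. Let $j'<j$. Given at most $m_{j'}^2\leq m$ successive intervals $I$, at most $2m$ of the intersections $I\cap J^r$ are nonempty, and $\|P_{I\cap J^r}w_r\|_1\leq4$. By \eqref{e2},
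\[
s_{\ell,j'}\Bigl(\frac1m\sum_rw_r\Bigr)\leq\frac8{m_{j'}}+2m\eps'\leq\frac9{m_{j'}}
\]
for small $\eps'$.
\end{proof}

Put $v=\delta/16$. The following lemma plays the part of the rapidly increasing sequences of \cite{GM}.

\begin{lemma}\label{exact}
Let $\ell\geq1$, and let $j$ be even. Every request in $\Q(S)$ has an answer $(R,\Phi)$ in which $\Phi$ is a $(k+4)$-frame, $\Phi[\cdot]\leq s_{k+4,j}$, $\Phi[\mu_R]>v$, and the move $z$ satisfies
\begin{equation}\label{ex}
s_{\ell,j'}(z)\leq9/m_{\min\{j,j'\}}\quad\text{for all $j'\neq j$.}
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{repeat}, with $g=1$, to the rule given by Lemma~\ref{first}. For each even $j_*$, it yields answers with $(k+3)$-frames and $\Phi[\mu_R]>\delta/8$, whose moves $w$ satisfy $s_{\ell,j'}(w)\leq9/m_{j'}$ for $j'<j_*$.

Use these answers as a new rule, with even parameters $j<j_1<j_2<\cdots$. Once the $i$th move $w_i$ is known, use \eqref{e3} to choose $j_{i+1}$ so that $s_{\ell,j'}(w_i)\leq9/m_{j+1}$ for all $j'\geq j_{i+1}$. Apply Lemma~\ref{repeat} to this rule, with the parameter $j$.

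Only \eqref{ex} for $j'>j$ remains to be checked. We have $s_{\ell,j'}(w_i)\leq9/m_{j+1}$ unless $j_i\leq j'<j_{i+1}$. This exception occurs for at most one $i$, and then $s_{\ell,j'}(w_i)\leq2$. Hence
\[
s_{\ell,j'}(z)\leq\frac1{m_j}\Bigl(2+\frac{9m_j^2}{m_{j+1}}\Bigr)\leq\frac3{m_j}.\qedhere
\]
\end{proof}

We now choose the set $B$ of Proposition~\ref{key}. Put $\gamma=v^2/100$.

\begin{lemma}\label{sets}
There are $B\in\Sigma_x$ and $L,\theta>0$ with the following property. Whenever $g\colon\Omega\to[0,1]$ is locally constant and $x(|g-\one_B|)<\gamma\theta$, there are sets $S_1,S_2\subset\Gamma$ of measure at least $\theta$ such that
\begin{align}
\xi((1-g)f)&\leq Lx(f)+2\gamma&&\text{for $\xi\in S_1$ and Borel $0\leq f\leq1$,}\label{S1}\\
\xi(g)&\leq2\gamma&&\text{for $\xi\in S_2$.}\label{S2}
\end{align}
\end{lemma}

\begin{proof}
Let $(\mathcal F_l)$ be increasing finite algebras that generate the Borel sets of $\Prob$. Let $\Lambda$ be the measure $\xi(dt)\,\nu(d\xi)$ on $\Omega\times\Prob$. For each Borel set $S\subset\Prob$, the density $g_S$ of $\int_S\xi\,d\nu$ with respect to $x$ is a splitting. For $\xi$ in an atom $S$ of $\mathcal F_l$ of positive measure, put $Y_l(t,\xi)=g_S(t)/\nu(S)$. Then $(Y_l)$ is the density martingale of $\Lambda$ with respect to $x\otimes\nu$, along the $\sigma$-algebras $\operatorname{Borel}(\Omega)\otimes\mathcal F_l$.

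Take $L>1/(\gamma\nu(\Gamma)^2)$. Put $V_l=\{\max_{i\leq l}Y_i>L\}$ and $V=\bigcup_lV_l$, and denote sections by superscripts. Doob's inequality gives $(x\otimes\nu)(V)\leq1/L$. Hence $x(V^\xi)<\gamma\nu(\Gamma)$ on a subset of $\Gamma$ of positive measure.

For $A\in\operatorname{Borel}(\Omega)\otimes\mathcal F_l$, one has
\[
\Lambda(A\setminus V)\leq\Lambda(A\cap\{Y_l\leq L\})\leq L(x\otimes\nu)(A).
\]
By the monotone class theorem, $\Lambda(A\setminus V)\leq L(x\otimes\nu)(A)$ for all Borel $A$. Thus $\xi\leq Lx$ outside $V^\xi$, for almost every $\xi$.

The sets $V_l^\xi$ increase to $V^\xi$, belong to $\Sigma_x$, and depend only on the atom of $\mathcal F_l$ that contains $\xi$. We can therefore find one such set $B$, and a set $S_1^0\subset\Gamma$ of positive measure, with $x(B)<\gamma\nu(\Gamma)$ and
\[
\xi(f\one_{\Omega\setminus B})\leq Lx(f)+\gamma\quad\text{for $\xi\in S_1^0$ and $0\leq f\leq1$.}
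\]
By Markov's inequality, $S_2^0=\{\xi\in\Gamma\colon\xi(B)<\gamma\}$ also has positive measure. Put $\theta=\frac12\min_i\nu(S_i^0)$. Given $g$, take
\[
S_i=\{\xi\in S_i^0\colon\xi(|g-\one_B|)<\gamma\}.
\]
Markov's inequality gives $\nu(S_i)\geq\theta$.
\end{proof}

Fix $g$, $S_1$, and $S_2$ as in Lemma~\ref{sets}. We next find answers whose frames almost annihilate the move but detect its product with $g$.

\begin{lemma}\label{pair}
Let $\ell\geq1$, and let $j$ be even. Every request $(Q,Z,\rho,a,\eps)$ in $\Q(S_1)\times\Q(S_2)$ has an answer $(R,\Psi)$ in which $\Psi$ is a $(k+5)$-frame, $\Psi[\cdot]\leq s_{k+5,j}$, the move $z$ satisfies \eqref{ex}, and
\[
\Psi[z]<\eps,\qquad \Psi[g\mu_R]>v^2/60.
\]
\end{lemma}

\begin{proof}
Put $t=2^{2^a}$, and choose $N\geq a$ with $t/N<\min\{\eps,v/12\}$. Let $\eps'$ be small, and put $\rho'=\rho+x+\mu_{Q^1}+\mu_{Q^2}$.

By Lemma~\ref{exact}, answer the request $(Q^1,Z,\rho',4N,\eps')$ by $(R^1,\Phi^1)$. Then answer $(Q^2,Z,\rho'+\mu_{R^1},a',\eps')$ by $(R^2,\Phi^2)$, where $a'$ lies beyond the interval of $\Phi^1$. Put $R=(R^1,R^2)$. For small $\eps'$, it satisfies \eqref{A1}, and $z=\mu_R-\mu_Q$ satisfies \eqref{ex}.

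The integrals of $|\Phi^1|$ against $x$, $\mu_Q$, $\mu_{R^2}$, and those of $|\Phi^2|$ against $\mu_Q$, $\mu_{R^1}$, are at most $2\eps'$. By \eqref{S1} and \eqref{S2}, for small $\eps'$,
\[
\Phi^1[g\mu_R]>v/3,\qquad \Phi^2[z]>5v/12,\qquad \Phi^2[g\mu_R]<2\gamma.
\]
Group $\Phi^1$ relative to $g\mu_R$, and $\Phi^2$ relative to $z$, both according to $a$-cells. The three inequalities persist. The resulting frames $(\varphi_\kappa)$ and $(\chi_\tau)$ have at most $t$ functions each.

Round $z(\varphi_\kappa)$ and $z(\chi_\tau)$ towards zero to multiples $\alpha_\kappa$ and $\beta_\tau$ of $1/N$. Then $\sum|\alpha_\kappa|\leq2$ and $v/3<\sum|\beta_\tau|\leq2$. Let $\Psi$ be the frame, on an interval $(a,b]$, consisting of the functions
\[
\psi_{\kappa\tau}=\tfrac14(\beta_\tau\varphi_\kappa-\alpha_\kappa\chi_\tau).
\]
We have $|\Psi|\leq\frac12(|\Phi^1|+|\Phi^2|)$, which gives \eqref{A2}. Similarly, $\Psi[\cdot]\leq s_{k+4,j}\leq s_{k+5,j}$. Since $|z(\psi_{\kappa\tau})|\leq(|\alpha_\kappa|+|\beta_\tau|)/(4N)$, we get $\Psi[z]\leq t/N<\eps$. Also,
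\[
\Psi[g\mu_R]\geq\frac14\Bigl(\frac{v^2}9-4\gamma\Bigr)>\frac{v^2}{60}.
\]

It remains to see that $\Psi$ is a $(k+5)$-frame. Each $\psi_{\kappa\tau}$ is supported in at most $2^{k+5}$ $a$-cells. A signed sum of $\Psi$ has the form $\frac12(\sum b_\kappa\varphi_\kappa+\sum c_\tau\chi_\tau)$, where $b_\kappa,c_\tau\in[-1,1]$ are multiples of $1/(2N)$. Now
\[
\sum_\kappa b_\kappa\varphi_\kappa=\frac1{2N}\sum_{l=1}^{2N}\ \sum_{2N|b_\kappa|\geq l}(\sign b_\kappa)\varphi_\kappa,
\]
and the same holds for the $\chi_\tau$. The signed sum is therefore an average of $4N$ functions $f\in W_{k+4}$ with $f\circ\pi_{4N}=0$. Hence it belongs to $W_{k+5}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Let $Q=(Q^1,Q^2)$, where $Q^i$ is $\nu$ conditioned on $S_i$. Fix $\ell\geq1$ and an odd $j\geq3$, and put $m=m_j$. Apply Lemma~\ref{repeat} to the request $(Q,\emptyset,\mu_Q,1,v^2/240)$. As the rule, answer the $i$th request by Lemma~\ref{pair}, with the parameter
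\[
j_i=\sigma(j,\Psi_1,\dots,\Psi_{i-1}),
\]
where $\Psi_1,\Psi_2,\dots$ are the frames produced. These frames form a $j$-admissible sequence, so their amalgam is a $(k+6)$-frame. The resulting move $h=\mu_R-\mu_Q=m^{-1}\sum_{i\leq d}z_i$ therefore satisfies
\begin{equation}\label{loud}
p_{k+6}(gh)\geq\frac{v^2}{120}-\frac{v^2}{240}=\frac{v^2}{240}.
\end{equation}

We show that $h$ itself is small. The $j_i$ are distinct and larger than $j$. Let $E$ be an interval of indices. If $j'>j$, then $j'=j_i$ for at most one $i$, so \eqref{ex} gives
\[
s_{\ell,j'}(z_E)\leq2+9m^2/m_{j+1}\leq3.
\]

To estimate $s_{\ell,j}(z_E)$, let $(\Theta_l)$ be any $j$-admissible sequence of $(\ell-1)$-frames, and put $j'_l=\sigma(j,\Theta_1,\dots,\Theta_{l-1})$. If $j'_l\neq j_i$, then
\[
\Theta_l[z_i]\leq s_{\ell,j'_l}(z_i)\leq9/m_{j+1}
\]
by \eqref{ex}. If $j'_l=j_i$, the injectivity of $\sigma$ gives $l=i$ and $\Theta_{l'}=\Psi_{l'}$ for all $l'<l$. For every such $l$ except the largest, we thus have $\Theta_l=\Psi_l$, and $\Theta_l[z_l]<1/d$. The largest contributes at most $2$. Consequently,
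\[
\frac1m\sum_l\Theta_l[z_E]\leq\frac1m\Bigl(\frac{9m^4}{m_{j+1}}+1+2\Bigr)\leq1 .
\]
By Lemma~\ref{repeat}(c), the measures $P_{J_i}z_i$ satisfy the hypotheses of Lemma~\ref{upper}. Hence
\[
p_\ell(h)\leq\frac{4(5m_{j-1})^\ell+1}{m_j}.
\]
By \eqref{e4}, we can make $\|h\|$ arbitrarily small by choosing first $\ell$ and then $j$.

Since $\theta Q^i\leq\nu$, the measure $\nu+\frac\theta2(R^1+R^2-Q^1-Q^2)$ is a probability, and it is absolutely continuous with respect to $\nu$. Its barycentre $x+\theta h$ therefore belongs to $D$. With \eqref{loud}, this yields
\[
\osc_x(g)\geq\frac{\theta v^2}{240(k+6)}.
\]
The right side does not depend on $g$. Letting $g\to\one_B$ in $L_1(x)$, we obtain $\osc_x(\one_B)>0$.
\end{proof}

\section{Proofs of the main results}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{embed} and~\ref{sd2p}, it suffices to show that $C$ has the KMP. Let $D\subset C$ be nonempty, closed, and convex. By Propositions~\ref{generic} and~\ref{key}, for all $x$ in a residual subset of $D$, every decomposition of $x$ is carried by $C$. By Lemma~\ref{edgar}, these points lie in the closed convex hull of $\ext D$. They are dense in $D$ by Baire's theorem.
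\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
(i)$\Rightarrow$(ii). A set with the strong diameter $2$ property fails the RNP.

\medskip
(ii)$\Rightarrow$(iii). Suppose that $K^{(\omega^\omega)}\neq\emptyset$. If $K$ is uncountable, then $C(K)$ contains every separable Banach space isometrically. If $K$ is countable, then it is homeomorphic to $[0,\alpha]$ with $\alpha\geq\omega^{\omega^\omega}$ (see \cite{Se} for both facts). In either case, $C(K)$ contains $C[0,\omega^{\omega^\omega}]$ isometrically. By Theorem~\ref{main}, (ii) fails.

\medskip
(iii)$\Rightarrow$(i). By compactness, $K^{(\omega^k)}=\emptyset$ for some $k\in\mathbb N$. Thus $K$ is homeomorphic to $[0,\alpha]$ with $\alpha<\omega^{\omega^k}$, and $C(K)$ embeds into $C[0,\omega^{\omega^k}]$. Proposition~\ref{PP} applies.
\end{proof}

\end{document}
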